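\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sZ}{\mathsf{Z}}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\title[Inviscid limit to large $BV$ solutions]{The inviscid limit from Navier--Stokes--Fourier to large $BV$ solutions with weak shocks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 \textit{Mathematics Subject Classification}. 35L65, 35L67, 35B35, 35Q31, 76N06}
\thanks{\textit{Key words and phrases}. Inviscid limit, Navier--Stokes--Fourier system, Relative entropy, $a$-contraction, Front tracking}

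\begin{document}
\begin{abstract}
We study the inviscid limit of the 1-d Navier--Stokes--Fourier system for an ideal gas with constant viscosity and heat conductivity comparable to the temperature. Consider an entropy solution of the full Euler system which has bounded variation, and small variation on short intervals. We prove that it is the limit of every family of viscous solutions whose data converge in relative energy, and that it is H\"older stable among such limits. Its amplitude and total variation may be large, and no pointwise or $BV$ bound is assumed on the viscous solutions. The main step shows that, in the presence of viscosity, $a$-contraction only requires weak shocks to be local attractors.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
We consider the Navier--Stokes--Fourier system for an ideal gas in mass coordinates,
\begin{equation}\label{nsf}
\begin{gathered}
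v_t-u_x=0,\qquad u_t+\Sigma_x=0,\qquad (c_v\theta+\tfrac12u^2)_t+(\Sigma u-\theta g)_x=0,\\
\Sigma=p-\tau,\qquad p=\frac\theta v,\qquad \tau=\nu\mu\frac{u_x}v,\qquad g=\nu k(\theta)\frac{\theta_x}v,
\end{gathered}
\end{equation}
where $c_v=1/(\gamma-1)$ and $\gamma>1$. We assume that $\mu>0$ is constant and that $k$ is smooth and bounded between two positive constants. The heat conductivity is thus $\nu\theta k(\theta)$. By a solution we mean a smooth $U=(v,u,\theta)$ with $v,\theta>0$ and $U-U_*\in C([0,\infty);H^2(\R))$, where $U_*=(1,0,1)$. For constant $k$, global strong solutions exist for data of any size \cite{LSX}, and they are smooth when the data are.

For $\nu=0$, \eqref{nsf} is the full Euler system. With the entropy $S=c_v\log\theta+\log v$, we measure distances by the relative energy
\begin{align*}
\E(U|\bar U)&=\tfrac12(u-\bar u)^2+c_v(\theta-\bar\theta)+\bar p(v-\bar v)-\bar\theta(S-\bar S)\\
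&=\tfrac12(u-\bar u)^2+\bar\theta\big(c_v\Phi(\theta/\bar\theta)+\Phi(v/\bar v)\big),\qquad \Phi(z)=z-1-\log z.
\end{align*}

Bianchini and Bressan \cite{BB} proved that small $BV$ solutions are limits of an artificial viscosity, leaving open the case of physical viscosity. Limits toward particular wave patterns are treated in \cite{GX,HWY,LWW}. For barotropic gases, compactness was obtained in \cite{CP}. Chen, Kang, and Vasseur \cite{CKaV} then showed, for a class of density dependent viscosities, that small $BV$ solutions are unique and stable among all inviscid limits. Their proof uses the $a$-contraction of viscous shocks \cite{KV}, which has recently been applied to planar barotropic shocks in two dimensions \cite{CCVW}.

For the full Euler system, stability among inviscid limits was shown for contact and entropy waves in \cite{VW,FLV}. Eo, Eun, and Kang \cite{EEK} obtained it for a single weak shock, after adding Brenner's volume diffusion to the system. Weak-$BV$ stability at the inviscid level is studied in \cite{CKrV,CFK,CV}, for bounded solutions with strong traces. In this paper we treat \eqref{nsf} itself, with general $BV$ solutions that need not be small.

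\begin{definition}
Let $\K\ni U_*$ be a compact subset of $\{v,\theta>0\}$, let $V_0,\epsilon>0$, and let $0<r\le\infty$. The class $\mathcal D(\K,V_0,\epsilon,r)$ consists of the functions $W:\R\to\K$ with $W-U_*\in L^1$, total variation at most $V_0$, and variation at most $\epsilon$ on every interval of length $r$.
\end{definition}

For $\epsilon$ small depending on $\K$, the $L^1$ theory \cite{Br} applies on each interval of length $r$. By finite speed of propagation these local solutions fit together into an entropy solution $\cS_tW$ for $0\le t\le cr$, and
\begin{equation}\label{lip}
\|\cS_tW-\cS_tW'\|_{L^1}\le C\|W-W'\|_{L^1}.
\end{equation}
By an entropy solution in $\mathcal D$ we mean a function with $\bar U(t)\in\mathcal D$ and $\bar U(t+t')=\cS_{t'}\bar U(t)$ for $0\le t'\le cr$. See \cite{BG} for the characterization of such trajectories by the entropy inequality. Given solutions $U^\nu$ of \eqref{nsf}, we set
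\[
E_0=\limsup_{\nu\to0}\int_\R\E(U^\nu(0)|\bar U(0))\,dx,\qquad
E_T=\limsup_{\nu\to0}\sup_{0\le t\le T}\int_\R\E(U^\nu(t)|\bar U(t))\,dx .
\]

Our main result is the following.

\begin{theorem}\label{thm:large}
For every $\K$ and $V_0$ there is $\epsilon_0>0$ with the following property. Let $\bar U$ be an entropy solution on $[0,T]$ in $\mathcal D(\K,V_0,\epsilon_0,r)$, for some $r>0$. Then there are $C,\alpha>0$ such that every family of solutions of \eqref{nsf} satisfies
\[ E_T\le C(E_0+E_0^\alpha). \]
In particular, if $E_0=0$, then $(v^\nu,u^\nu,c_v\theta^\nu+\frac12|u^\nu|^2)$ converges in $L^\infty(0,T;L^1_{loc})$ to the corresponding quantities for $\bar U$.
\end{theorem}

For small data the estimate holds for all times with exponent $1/2$.

\begin{theorem}\label{thm:small}
There are $\epsilon_0,C>0$ such that, if $\bar U(0)-U_*\in L^1$ has total variation at most $\epsilon_0$ and $\bar U(t)=\cS_t\bar U(0)$, then every family of solutions of \eqref{nsf} satisfies
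\[ E_T\le C\big(E_0+\sqrt{E_0T}\big)\qquad\text{for all }T>0. \]
\end{theorem}

The viscous data may oscillate, concentrate, or approach vacuum as $\nu\to0$. This freedom lets us restart the argument at positive times, which is how we pass from small to large variation. It also gives a statement with hypotheses on the data alone.

\begin{cor}\label{cor}
Let $\bar U(0):\R\to\K$ have total variation at most $V_0$, with $\bar U(0)-U_*\in L^1$ and all jumps at most $\epsilon_0(\K,V_0)/2$. Then there is $T>0$ such that $E_0=0$ implies $E_T=0$. This applies to continuous $BV$ data of any size.
\end{cor}

We do not treat strong shocks. Constant heat conductivity is covered only under a bound on the temperature; see Section \ref{sec:app}.

Our analysis near a shock is related to the notion of a local attractor used by Faile \cite{Fa}. For a shock of size $s$ and the weight $1+As$, he expands the dissipation to second order at the shock. Its sign is decided by the form $-A\nabla^2\eta(f'-\lambda_iI)+r_i^t\nabla^2\eta f''$ on the span of the other eigenvectors. For the acoustic families this form is negative definite when $A$ is large (see also \cite{GKV}). Such an expansion says nothing about distant states. These are the difficulty for \eqref{nsf}, because $v$ is not diffused and the energy flux is not bounded by the energy.

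We show that local attraction is nevertheless enough. On each short time interval one of three things happens.
\begin{enumerate}
\item There is energy near the shock, and we gain by jumping over it.
\item There is enough dissipation to pay for a crude estimate.
\item The solution is close to the viscous profile outside a small set of particles. We recover the flux through that set from the conservation laws, and expand around the profile on the rest.
\end{enumerate}

Several other ingredients are borrowed. The viscous part of the expansion follows \cite{KV,KVW}. Weighted front tracking with shifted shocks comes from \cite{CKrV,CKaV}, and the use of the shifts to obtain a H\"older estimate comes from \cite{CFK}. The weight for contacts, which is built into $\E$, is that of \cite{SV}. The sign for rarefactions goes back to \cite{CFL}.

\section{Preliminaries}
The entropy satisfies $S_t=g_x+\nu d$, where $d=(\mu u_x^2+k\theta_x^2)/(v\theta)$. Hence for a constant state $\bar U$,
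\begin{equation}\label{rel}
\partial_t\E(U|\bar U)+\partial_xF(U|\bar U)=-\nu\bar\theta d,\qquad F(U|\bar U)=(\Sigma-\bar p)(u-\bar u)-(\theta-\bar\theta)g.
\end{equation}
We write $\E_*,F_*$ when $\bar U=U_*$. For $\bar U,\bar U'$ in a compact set,
\begin{equation}\label{elem}
\E(U|\bar U)\le C\E(U|\bar U')+C|\bar U-\bar U'|^2,\qquad |U-\bar U|+|S-\bar S|\le C(\sqrt\E+\E).
\end{equation}
The definition of $d$ and $v_t=u_x$ give
\begin{equation}\label{dd}
\begin{gathered}
|\partial_x\sqrt\theta|\le C\sqrt{dv},\qquad |u_x|\le C\sqrt{dv\theta},\qquad |\partial_t\sqrt v|\le C\sqrt{d\theta},\\
|\partial_t\log v|+\nu^{-1}(|\tau|+|g|)\le C\sqrt{dp}.
\end{gathered}
\end{equation}

A \emph{front} consists of states $U_\pm$, weights $a_\pm$, and a path $h$. Writing $[\cdot]$ for the right value minus the left value, its \emph{production} on $[t_0,t_1]$ is
\[ \mathcal P=\int_{t_0}^{t_1}\big([aF]-\dot h[a\E]\big)(t,h(t))\,dt. \]
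For piecewise constant $a$ and $\bar U$, \eqref{rel} shows that $\int a\E(U|\bar U)\,dx$ changes by the sum of the productions minus $\nu\iint a\bar\theta d$. The first two lemmas control all fronts other than shocks.

\begin{lemma}\label{lem:flux}
Suppose $\nu\le1$ and $\int\E_*(0)\,dx\le E$. There is a function $\varpi(\delta)$, independent of $\nu$ and tending to $0$ with $\delta$, such that for all $x$, all $0\le t_2-t_1\le\delta$, and all $\Psi_1,\Psi_2:\R\to\K$,
\[
\Big|\int_{t_1}^{t_2}\Sigma(t,x)\,dt\Big|\le\varpi(\delta),\qquad
\Big|\int_{t_1}^{t_2}u(t,x)\,dt\Big|\le\varpi(\delta)+C\sum_{i=1,2}\int_\R\E(U(t_i)|\Psi_i).
\]
Moreover $\int_0^T\int_x^{x+1}(|\tau|+|g|)\le C_{E,T}\sqrt\nu$.
\end{lemma}
\begin{proof}
By \eqref{rel}, $\int\E_*(t)+\nu\iint d\le E$. Let $\chi\ge0$ be a bump of integral one supported within distance $\ell$ of $x$. By Jensen's inequality, $m(t)=\int\chi v$ lies between positive constants depending on $\ell$ and $E$. The function $\varphi(t,x')=\int_{-\infty}^{x'}\chi(1-v/m)$ has compact support and $|\varphi|\le1$. Using $v_t=u_x$ and integrating by parts, $|\varphi_t|\le C_{\ell,E}(1+|u|)$. Testing the momentum equation with $\varphi$ gives
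\[ \frac d{dt}\int u\varphi=\int u\varphi_t+\int\chi\Sigma-\frac1m\int(\chi\theta+\nu\mu\chi'u). \]
Thus $|\int_{t_1}^{t_2}\int\chi\Sigma|\le C\sqrt{\ell E}+C_{\ell,E}(t_2-t_1)$.

On the support of $\chi$, the conservation laws show that $\int\Sigma\,dt$ oscillates by at most $C\sqrt{\ell E}$, and $\int u\,dt$ by at most $\sum_i\int_{x-\ell}^{x+\ell}v(t_i)$. Since $v\le C(1+\E)$, the first two bounds follow by taking $\ell$ small and then $\delta$ small.

By \eqref{dd}, $p\le\Sigma+p/2+C\nu^2d$. Hence $\iint\chi p\le C_{E,T}$ when $\ell=2$. The last bound follows from \eqref{dd} and Cauchy--Schwarz.
\end{proof}

We call a line $x=x_0+\sigma t$ \emph{good} if $\int_0^T(|\tau|+|g|)\,dt\le\nu^{1/4}$ along it. For each $\sigma$ in a bounded set, every interval of length $C\nu^{1/4}$ contains the intercept of a good line.

\begin{lemma}\label{lem:rar}
Let $U_\pm$ be joined by a weak rarefaction, with $s=[\bar u]>0$ and $\sigma=[\bar p]/s$. Then for every $U$,
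\[ [F]-\sigma[\E]\le Cs^3+Cs(|\tau|+|g|). \]
\end{lemma}
\begin{proof}
The terms containing $\tau,g$ are $s\tau+[\bar\theta]g$. In the remaining terms $u$ cancels, leaving a constant minus
\[ s\big(p+\sigma^2v-\sigma s^{-1}[\bar\theta]S\big). \]
The function in parentheses is convex in $(v,S)$ with positive definite Hessian, because $p=v^{-\gamma}e^{S/c_v}$. Its gradient at $U_-$ is $O(s)$, so its infimum is within $Cs^2$ of its value there. At $U=U_-$ the remaining terms equal $\sigma s^2-\sigma\E(U_-|U_+)=O(s^3)$.
\end{proof}

We next show that small dissipation keeps a solution close to a constant. Call $(t,x)$ \emph{regular with constant $D$} if $\frac12\le v(t,x)\le2$ and one of the two unit intervals ending at $x$ has the following properties at time $t$:
\begin{itemize}
\item on it, $\int\E_*\le1$ and $\int d\le D$;
\item on its subinterval of length $z$ ending at $x$, $\int v\le Cz$, for every $z\le1$.
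\end{itemize}
That subinterval contains a point where $\theta\le C/z$. So \eqref{dd} gives $\theta(t,x)\le C(1/z+zD)$, and therefore $\theta^2\le C(1+D)$. Since $(\theta-1)^2\le C(1+\theta)\Phi(\theta)$, for $\nu\le1$ we obtain at regular points
\begin{equation}\label{reg}
\begin{gathered}
|F_*|\le CN,\qquad |u|+|\Sigma-1|+|g|\le C(\sqrt{\E_*}+N),\\
N:=(1+D)\E_*+\nu(1+d).
\end{gathered}
\end{equation}

In the next two lemmas $K$ is an interval with $3\le|K|\le100$, and $K^-$ is $K$ shortened by one at each end. For a time interval $I$ we write $D(t)=\int_Kd\,dx$ and $d_I(x)=\int_Id\,dt$.

\begin{lemma}\label{lem:A}
There are $T_0\in(0,1/(2\sqrt\gamma))$ and $\eta_0>0$ with the following property. Suppose $|I|\le T_0$, $\nu\le\rho\le\eta_0$, $\iint_{I\times K}d\le\eta_0$, and $\int_K\E_*(t_1)\le\rho$ for some $t_1\in I$. Then $\sup_I\int_{K^-}\E_*\le2\rho$. Moreover, at some $x\in K$,
\[ \int_I|F_*|\,dt\le C\rho,\qquad \int_I(|u|+|\Sigma-1|+|g|)\,dt\le C\sqrt\rho. \]
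\end{lemma}
\begin{proof}
For $0\le z\le1$ let $K_z$ be the $z$-neighborhood of $K^-$. Let $I_z\subset I$ be the largest interval containing $t_1$ on which $\int_{K_z}\E_*\le2\rho$. These intervals shrink as $z$ grows. On $I_z\times K_z$, \eqref{dd} gives $\theta\le C(1+D)$, and then
\[ |\sqrt{v(t,x)}-\sqrt{v(t_1,x)}|\le C\sqrt{d_I(x)}. \]
In particular $v\le C(1+f)$ there, where $f=\E_*(t_1,\cdot)+d_I$.

Let $G\subset K$ be the set where the maximal function of $f1_K$ is at most a small constant $c$. Since $\int_Kf\le2\eta_0$, we have $|K\setminus G|\le1/4$ for small $\eta_0$. If an endpoint $x$ of $K_z$ lies in $G$, then $(t,x)$ is regular with constant $D(t)$ for all $t\in I_z$. By Fubini's theorem and the definition of $I_z$,
\[ \int_0^1\int_{I_z}\sum_{x\in\partial K_z}N\,dt\,dz\le\int_I\big(2\rho(1+D)+\nu(2+D)\big)dt\le C\rho(T_0+\eta_0). \]
So there is $z$ with $\partial K_z\subset G$ for which the inner integral is at most $C\rho(T_0+\eta_0)$. By \eqref{rel} and \eqref{reg}, $\int_{K_z}\E_*$ changes on $I_z$ by at most $C\rho(T_0+\eta_0)<\rho$. Hence $I_z=I$. The flux bounds hold at $\partial K_z$ by \eqref{reg}.
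\end{proof}

\begin{lemma}\label{lem:B}
Let $|I|=T_0$, let $K_0\subset K$ be an interval of length $3$, and let $\epsilon\ge\nu$ be sufficiently small. Suppose $\iint_{I\times K}d\le\epsilon$ and $\int_{K_0}\E_*(t_1)\le\epsilon$ for some $t_1\in I$. Then
\[ \sup_I\int_{K^-}\E_*\le C\epsilon,\qquad |\sqrt v-1|\le C(\sqrt\epsilon+\sqrt{d_I})\ \text{ on }I\times K. \]
\end{lemma}
\begin{proof}
Lemma \ref{lem:A} gives $\sup_I\int_{K_0^-}\E_*\le2\epsilon$. Let $K'$ be a maximal closed interval with $K_0^-\subset K'\subset K$ and $\sup_I\int_{K'}v\le1000$. On $I\times K'$, \eqref{dd} gives
\[ |u|+|\theta-1|\le C(\sqrt{\epsilon+D}+D),\qquad \operatorname{osc}_{t\in I}\sqrt v\le C\sqrt{d_I}. \]

Choose $t'$ and $t''$ in the first and last quarters of $I$ with $D(t'),D(t'')\le C\epsilon$, and put $T'=t''-t'$. By the momentum equation, $\int_{t'}^{t''}\Sigma\,dt$ oscillates by at most $C\sqrt\epsilon$ over $K'$. It equals $T'+O(\sqrt\epsilon)$ at a point of $K_0^-$ where $d_I+\E_*(t',\cdot)\le C\epsilon$. Thus $P(x)=\int_{t'}^{t''}p\,dt$ satisfies
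\[ |P-T'|\le C\sqrt\epsilon+C\nu\sqrt{d_IP}\qquad\text{on }K'. \]
Solving this quadratic inequality gives $|(P/T')^{\pm1/2}-1|\le C(\sqrt\epsilon+\nu\sqrt{d_I})$.

By the mean value theorem, $v(t,x)P(x)=\int_{t'}^{t''}\theta\,dt=T'+O(\sqrt\epsilon)$ for some $t=t(x)\in[t',t'']$. This proves the bound on $\sqrt v$ in $I\times K'$. Together with \eqref{dd} it also gives $|\log v(t',x)|\le C(\sqrt\epsilon+\sqrt{d_I}+d_I)$. Hence $\Phi(v(t',x))\le C(\epsilon+d_I)$.

It follows that $\sup_I\int_{K'}v\le300$, so $K'=K$. It also follows that $\int_K\E_*(t')\le C\epsilon$, and Lemma \ref{lem:A} finishes the proof.
\end{proof}

We also need the profile of a weak shock. Let $\sigma_*=\sqrt\gamma$ and $\mu'=k(1)(\gamma-1)^2/\gamma$.

\begin{lemma}\label{lem:prof}
Let $(U_*,U_+,\sigma)$ be a $3$-shock with $s=-u_+>0$ small. For $\nu=s$, \eqref{nsf} has a traveling wave $\tilde U(x-\sigma t)$ joining $U_*$ to $U_+$. The function $y=-\tilde u/s$ increases from $0$ to $1$, and we take $y(0)=1/2$. With $\omega=y'$,
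\begin{gather*}
\omega=\Big(\frac{\gamma+1}{2(\mu+\mu')}+O(s)\Big)y(1-y),\qquad \tilde v'=\frac{s\omega}\sigma,\qquad \tilde\theta'=-s\omega\Big(\frac{\gamma-1}{\sigma_*}+O(s)\Big),\\
|\tilde U''|\le Cs\omega,\qquad |\tilde\tau|+|\tilde g|+|\tilde\tau'|+|\tilde g'|+|\tilde S'|\le Cs^2\omega .
\end{gather*}
\end{lemma}
\begin{proof}
This is the usual center manifold reduction. For unit viscosity the profile equations are $v=1-u/\sigma$ and
\[ \mu u'/v=p-1-\sigma u,\qquad \theta k\theta'/v=u-\sigma c_v(\theta-1)+\sigma u^2/2. \]
At $U_*$ and $\sigma=\sigma_*$, the linearization has one negative eigenvalue and the kernel $\theta-1=(\gamma-1)u/\sigma_*$. So there is a center manifold $\theta=\Theta(u,\sigma)$ containing both rest points. On it $u'=b(u,s)\,u(u+s)$, with $b\in C^2$.

Take $\sigma=\sigma_*$ and add $(\gamma-1)/\sigma_*$ times the second equation to the first. The linear terms cancel, and we get $(\mu+\mu')u'=\frac{\gamma+1}2u^2+O(u^3)$. This identifies $b(0,0)$. The estimates follow by rescaling, using $-\sigma\tilde S'=\tilde g'+s\tilde d$ for the last one.
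\end{proof}

In particular $\omega$ is comparable at points a unit distance apart, and $\omega(\xi\pm z)\le Ce^{-cz}\omega(\xi)$ for $\pm\xi\ge0$ and $z\ge0$. Finally we recall the nonlinear Poincar\'e inequality of Kang and Vasseur.

\begin{lemma}[{\cite[Proposition 3.3]{KV}}]\label{lem:KV}
For every $C_0$ and all sufficiently small $\delta_0>0$ the following holds. If $\int_0^1W^2dy\le C_0$ and $\sqrt{y(1-y)}\,W_y\in L^2(0,1)$, then
\begin{multline*}
(1+\delta_0)\int W^2+\frac23\int W^3+\delta_0\int|W|^3-(1-\delta_0)\int y(1-y)W_y^2\\
\le\frac1{\delta_0}\Big(\int W^2+2\int W\Big)^2 .
\end{multline*}
\end{lemma}

\section{Computing the production of a weak shock}
This section proves the following estimate.

\begin{prop}\label{prop:shock}
Given $\K$, for every sufficiently large $A$ there are $s_0,\beta_0,C_A>0$ with the following property. Let $(U_-,U_+,\sigma)$ be a $3$-shock in $\K$ with $s=u_--u_+\le s_0$. Let $a_+=a_-e^{As}$ and $0<\beta\le\beta_0$. Then there is $C_{s,\beta}$ such that, for every $\nu$, every solution of \eqref{nsf}, and every $(t_0,x_0)$, some continuous, nondecreasing, piecewise linear path $h$ with $h(t_0)=x_0$ satisfies
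\[
\mathcal P+a_-\beta s\int_{t_0}^{t_1}|\dot h-\sigma|\,dt\le\nu\iint_{|x-h(t)|\le C_{s,\beta}\nu}a\bar\theta d+a_-\big(C_As\beta^2(t_1-t_0)+C_{s,\beta}\nu\big)
\]
for all $t_1\ge t_0$. Here $a\bar\theta=a_\pm\theta_\pm$ for $\pm(x-h)>0$, and the double integral is over times in $[t_0,t_1]$. The mirror statement holds for $1$-shocks.
\end{prop}

A Galilean change and a rescaling move $U_-$ to $U_*$, changing $\mu$, $k$, and $A$ by bounded factors. We also take $a_-=1$, and multiply $t$ and $x$ by $s/\nu$ so that $\nu=s$. We set
\[ L=(\log A)^2,\qquad \rho=A^{-1/2},\qquad s\le A^{-10}, \]
and fix an integer $R_0\ge30$, to be chosen in terms of $\beta$. The constants $c,C$ do not depend on $A,s,R_0$, and $o(1)$ refers to $A\to\infty$.

We apply Lemmas \ref{lem:A} and \ref{lem:B} in the variables $(t,x)/L$. This preserves $\iint d$, divides $\int\E_*\,dx$ by $L$, and multiplies $d_I$ by $L$.

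\subsection{Layers}
For $\xi\in[-\infty,\infty]$ let
\[ a=e^{Asy(\xi)},\qquad \E=\E(U|\tilde U(\xi)),\qquad \cH=a\E,\qquad \cQ=aF(U|\tilde U(\xi)). \]
For fixed $\xi$ we have $\partial_t\cH+\partial_x\cQ=-sa\tilde\theta d$. With $w=U-\tilde U$,
\begin{equation}\label{dE}
\begin{gathered}
\partial_\xi\E=-\tilde u'w_u+\tilde p'w_v-\tilde\theta'(S-\tilde S),\\
\cQ/a=F_*-(\tilde p-1)u-\tilde u(\Sigma-1)+(\tilde\theta-1)g+(\tilde p-1)\tilde u .
\end{gathered}
\end{equation}
By \eqref{elem} and Lemma \ref{lem:prof}, for all $U$,
\begin{gather}
\partial_\xi\cH\ge s\omega\big(cA(\E+\E_*)-C/A\big),\qquad |\partial_\xi\cH|+|\partial_\xi^2\cH|\le Cs\omega(A\E_*+1/A),\label{H}\\
|\partial_\xi\cQ|\le Cs\omega\big(A|F_*|+|u|+|\Sigma-1|+|g|+s\big).\label{Q}
\end{gather}
At regular points, \eqref{reg} bounds the right side of \eqref{Q} by $Cs\omega(AN+1/A)$.

A \emph{layer} with center $X$ and interval $J\ni X$ is the function $\xi(x)$ equal to $x-X$ on $J$, to $-\infty$ on the left of $J$, and to $+\infty$ on its right. It is \emph{sharp} if $J=\{X\}$ and \emph{standard} if $J=[X-L,X+L]$. Its functional is $\F=\int\cH(U,\xi(x))\,dx$. Only changes of $\F$ matter, so we integrate over a large fixed interval and add the accumulated flux out of its ends. By \eqref{H}, replacing a layer $\xi$ by a layer $\xi'\le\xi$ changes $\F$ by at most
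\begin{equation}\label{mono}
s\int\big(y(\xi)-y(\xi')\big)\big(C/A-cA\E_*\big)\,dx .
\end{equation}

\subsection{The three kinds of steps}
We build the layer in consecutive steps. To describe one step, translate its initial time and center to $0$. Put $I=[0,T_0L]$, $\cT=[-(R_0+5)L,(R_0+5)L]$, and
\[ e(t,X)=\int_{X-L}^{X+5L}y(x-X)\E_*(t,x)\,dx. \]
The dissipation outside $\cT$ is never used. We omit its contribution $-s\iint a\tilde\theta d$ from the change $\Delta\F$. Fix a small $\eta>0$ such that Lemma \ref{lem:B} with $\epsilon=\eta\rho$ bounds the energy by $\rho$.

\textbf{Jump step: $e(0,0)\ge A^{-7/4}$.} We replace the standard layer at $0$ by the standard layer at $6L$. By \eqref{mono} this changes $\F$ by at most $CsL/A-csAe(0,0)$. We then keep the layer at rest for a time $t^*\le1$ so short that
\begin{equation}\label{jump}
\Delta\F\le-csA^{-3/4}.
\end{equation}

In the other two cases $e(0,0)<A^{-7/4}$, and so $\int_{2L}^{5L}\E_*(0)\le2A^{-7/4}$.

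\textbf{Noisy step: $\iint_{I\times[-30L,30L]}d\ge\eta\rho$.} Let $t^*$ be the first time at which this integral, taken over $[0,t^*]$, reaches $\eta\rho$. Lemma \ref{lem:A} and \eqref{Q} give a point $x_*\in[2L,5L]$ where
\[ \int_0^{t^*}|\cQ(+\infty)-\cQ(-\infty)|\,dt\le CsLA^{-3/4}. \]
We replace the standard layer at $0$ by the sharp layer at $x_*$. At time $t^*$ we replace this by the standard layer at $6L$. By \eqref{mono},
\begin{equation}\label{noisy}
\Delta\F\le CsL/A+CsLA^{-3/4}-cs\rho\le-csA^{-1/2}.
\end{equation}

\textbf{Quiet step: all remaining cases.} A cell $[jL,(j+1)L]$ is \emph{calm} if, on it, $\int\E_*(0)\le\rho L$ and $\int d_I\le\rho$. By Lemma \ref{lem:B}, all cells in $[-29L,29L]$ are calm. Let $R^\pm\le R_0$ be the largest integers such that all cells in $[-(R^-+2)L,(R^++2)L]$ are calm, and put $J=[-R^-L,R^+L]$. Apply Lemma \ref{lem:B} to each three consecutive calm cells. On every cell of $J$ and on the two adjacent cells, for $t\in I$,
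\begin{equation}\label{calm}
\int_{\rm cell}\E_*\le C\rho L,\qquad |\sqrt v-1|\le C\big(\sqrt\rho+\sqrt{Ld_I}\big).
\end{equation}

We use the layer with this fixed interval $J$ and with center given by
\[ \dot X=\sigma+L^2Y/s,\qquad X(0)=0,\qquad Y=\int_J\partial_\xi\cH(U,x-X)\,dx. \]
The step ends at $t^*=T_0L$, unless it is \emph{interrupted} earlier by $e(t,X(t))$ reaching $A^{-7/4}$. In that case the next step is a jump. From now on $\omega$ is evaluated at $\xi=x-X(t)$. Since $\omega\le Cy$, \eqref{calm} gives
\begin{equation}\label{wen}
\int_J\omega\E_*\le CA^{-7/4}
\end{equation}
as long as $|X|\le L$. By \eqref{H}, $|\dot X-\sigma|\le CL^2A^{-3/4}$. Hence $X$ increases and stays in $[0,L]$.

Define the \emph{tail} of a step by $\mathsf c=\sum_\pm\omega(\pm(R^\pm-1)L)$ for a quiet step, and by $\mathsf c=\sum_\pm\omega(\pm L)$ otherwise. Between consecutive steps the center is unchanged, but the interval may change. Any point gained or lost lies in the interval of a quiet step, where \eqref{calm} holds. By \eqref{H}, the change costs at most $CAs$ times the sum of the two tails. We therefore add $CAs\,\mathsf c$ to $\Delta\F$ in every step. This does not affect \eqref{jump} or \eqref{noisy}.

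\subsection{Exceptional particles in a quiet step}
Let
\[ B=\Big\{x\in J:\ \sup_{0<z\le1}\frac1{2z}\int_{x-z}^{x+z}d_I>\frac{A^{-1/4}}L\Big\},\qquad G=J\setminus B, \]
and let $\mathsf m$ be the largest measure of $B$ in a cell. The maximal inequality gives $\mathsf m\le CLA^{-1/4}$. By \eqref{calm}, on $I\times G$ we have $|v-1|\le CA^{-1/8}$, and every point $(t,x)$ is regular with constant $\int_{x-1}^{x+1}d$.

Differentiating the functional gives
\[ \frac{d\F}{dt}=\mathcal N+\int_B\partial_\xi\cQ\,dx+\mathcal C,\qquad \mathcal N=-\dot XY+\int_G\partial_\xi\cQ\,dx-s\int_\cT a\tilde\theta d\,dx. \]
Here $\mathcal C$ is the sum of $\cQ(+\infty)-\cQ(\xi)$ at the right end of $J$ and $\cQ(\xi)-\cQ(-\infty)$ at the left end. We have no pointwise bound for the last two terms of $d\F/dt$, but their time integrals are small.

\begin{lemma}\label{lem:bad}
For $t'\le t^*$,
\[ \Big|\int_0^{t'}\Big(\int_B\partial_\xi\cQ\,dx+\mathcal C\Big)dt\Big|\le CsL\big(A^{-3/4}\mathsf m+A\,\mathsf c\big). \]
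\end{lemma}
\begin{proof}
Fix $x\in J$ and let $J_x=J\cap[x-1,x+1]$. Evaluate $\cH$ and $\cQ$ at $U(t,x')$ and at $\xi=x-X(t)$, which does not depend on $x'$. Then
\[ \frac d{dt}\partial_\xi\cH+\partial_{x'}\partial_\xi\cQ=-\dot X\partial_\xi^2\cH-s(a\tilde\theta)'d. \]
Put
\[ m_x=\sup_{t\le t^*}\ \omega(x-X)\Big(A\int_{J_x}\E_*+1/A\Big). \]
We integrate the identity in time and between $x$ and $x'\in J_x$. By \eqref{H}, the values of $\int_0^{t'}\partial_\xi\cQ\,dt$ at $x$ and $x'$ differ by at most $CsLm_x$.

Now average over $x'\in G\cap J_x$, a set of measure at least $1/2$. These points are regular with constant $D=\int_{x-2}^{x+2}d$, and $\int_I(1+D)\,dt\le CL$. By \eqref{reg} and \eqref{Q} the average is at most $CsLm_x$. Therefore
\[ \Big|\int_0^{t'}\partial_\xi\cQ(U(t,x),x-X)\,dt\Big|\le CsLm_x. \]
By \eqref{wen} and \eqref{calm}, $m_x\le C\min(A^{-3/4},A\sup_t\omega)$. We use the first bound on the four central cells and the second on the others. This gives $\int_Bm_x\,dx\le CA^{-3/4}\mathsf m$.

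The same argument applies to $\cQ(\pm\infty)-\cQ(\xi)$ at the ends of $J$, because $|\int_\xi^{\pm\infty}\omega|\le C\omega(\xi)$ for $\pm\xi\ge0$. It bounds the integral of $\mathcal C$ by $CsLA\,\mathsf c$.
\end{proof}

\subsection{Expansion at the profile}
Let $\hat d=(d-C_1s^2\omega)_+$, where $C_1$ is a sufficiently large constant, and set
\[ \mathcal G(t)=\int_\cT\hat d\,dx+\int_J\omega\E\,dx+L^{-2}|\dot X-\sigma|^2. \]

\begin{lemma}\label{lem:exp}
For $t\le t^*$ we have $\mathcal N\le-cs\,\mathcal G+Cs(\mathsf m/A+\mathsf c)$.
\end{lemma}
\begin{proof}
Note that $-\dot XY=-\sigma Y-sL^{-2}|\dot X-\sigma|^2$. Let $D=\int_\cT d$. If $D\ge A^{-1/2}$, then \eqref{reg}, \eqref{Q}, and \eqref{wen} give
\[ \int_G|\partial_\xi\cQ|\le CsA^{-3/4}(1+D)=o(1)sD. \]
The lemma then follows from \eqref{H}. So assume $D<A^{-1/2}$. By \eqref{dd} and \eqref{calm}, $|w_u|+|w_\theta|\le CA^{-1/8}$ on $J$. Hence $|w|\le CA^{-1/8}$ on $G$.

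\textbf{Step 1: the expansion.}
Let $\mathcal R=\partial_\xi(\cQ-\sigma\cH)-sa\tilde\theta d$ and $\Gamma=a(\tilde\tau w_u+\tilde gw_\theta)$. Write $p(U|\tilde U)$ and $\theta(U|\tilde U)$ for the first order Taylor remainders of $p$ and $\theta$ as functions of $(v,S)$. We use \eqref{dE}, the relations $p_S=-\theta_v$ and $s\theta d=\tau u_x+g\theta_x$, and the profile equations
\[ \sigma\tilde v'=-\tilde u',\qquad \sigma\tilde u'=\tilde p'-\tilde\tau',\qquad \sigma\tilde S'=-\tilde g'-s\tilde d. \]
They give the identity
\begin{align*}
\frac{\mathcal R+\Gamma_x}a={}&s\omega\Big\{A\big((p-\tilde p)w_u-\sigma\E\big)+p(U|\tilde U)\Big\}\\
&-(\tau-\tilde\tau)(\partial_xw_u+As\omega w_u)-(g-\tilde g)(\partial_xw_\theta+As\omega w_\theta)\\
&+sw_\theta(d-\tilde d)-\sigma\tilde S'\,\theta(U|\tilde U).
\end{align*}
Put $w'=(\partial_xw_u,\partial_xw_\theta)$. On $G$ the last two lines equal
\[ -s\big(\mu(\partial_xw_u)^2+k(1)(\partial_xw_\theta)^2\big)+o(1)s\big(|w'|^2+\omega|w|^2\big). \]

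The quadratic part of the expression in braces is the counterpart for \eqref{nsf} of the form in \cite{Fa}. To expand it, let
\[ w_\perp=\big(w_v+w_u/\sigma_*,\ w_\theta-(\gamma-1)w_u/\sigma_*\big). \]
At $U_*$, the quadratic part of $(p-\tilde p)w_u-\sigma\E$ is $-\frac{\sigma_*}2(w_{\perp,1}^2+c_vw_{\perp,2}^2)$. On the line $w_\perp=0$, its cubic part is $(1+\frac{\gamma-2}3)w_u^3$, and the quadratic part of $p(U|\tilde U)$ is $\frac{\gamma+1}2w_u^2$. The coefficients at $\tilde U$ differ from these by $O(s)$. By Young's inequality, the expression in braces is at most
\begin{equation}\label{taylor}
\frac{\gamma+1}2\Big(w_u^2+\frac23Aw_u^3\Big)-cA|w_\perp|^2+CAw_u^4+o(1)|w|^2\qquad\text{on }G.
\end{equation}

To remove $\Gamma_x$, write $\int_G\Gamma_x=\int_J\Gamma_x-\int_B\Gamma_x$. The first term is $O(s^2\mathsf c)$. On $B$ we use $|\Gamma_x|\le Cs^2\omega(1+d+\E)$, and we bound $-\sigma\partial_\xi\cH$ by \eqref{H}.

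\textbf{Step 2: normalization.}
Set $W_1=Aw_u$ and $W_2=A\sigma_*w_\theta/(\gamma-1)$ on $J$, and extend both by zero. Norms below are taken with respect to $\omega\,dx=dy$. Define
\begin{gather*}
\sE=A^2\int_J\omega\E,\qquad \sD=A^2\int_G|w'|^2+A^2\int_{\cT\setminus G}d,\qquad \sY=AY/s,\\
\sT=A^2\int_G\omega|w_\perp|^2+\int_B\omega(1+A^2\E),\qquad \sZ=\sE+\sD+\sT.
\end{gather*}
Then $\sE\le CA^{1/4}$ and $\sT\le C\sE+1$. Also
\[ c\|W_1\|_2^2\le\sE\le C(\|W_1\|_2^2+\sT),\qquad \|W_1-W_2\|_2^2\le C\sT. \]

Let $\hat W_i$ be the function on $\R$ with derivative $1_G\partial_xW_i$ which agrees with $W_i$ at $\xi=0$. By \eqref{calm} and the bound on $\mathsf m$, the integral of $v$ over the part of $B$ in any cell is at most $CLA^{-1/4}$. So \eqref{dd} gives
\[ |W_i-\hat W_i|^2\le o(1)(1+|\xi|)\sZ\ \text{ on }J,\qquad W_i^2+\hat W_i^2\le C(1+|\xi|)\sZ\ \text{ on }\R. \]
Since $\omega$ decays exponentially, for each fixed $q<\infty$,
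\begin{equation}\label{norms}
\begin{gathered}
\|W_i\|_q^2+\|\hat W_i\|_q^2\le C_q\sZ,\qquad \|W_1-\hat W_i\|_2^2\le o(1)\sZ+C\sT,\\
\|W_1\|_4^4\le C(L\sE+A^{-1})\sZ.
\end{gathered}
\end{equation}
For the last bound, split at $|\xi|=L$ and use $|W_1|\le A$ in the outer region. In particular $A^{-1}\|W_1\|_4^4=o(1)\sZ$, which controls the quartic term of \eqref{taylor}. Step 1 now gives
\begin{equation}\label{main}
\begin{aligned}
\frac{A^2}s\mathcal N\le{}&\frac{\gamma+1}2\int_G\omega\Big(W_1^2+\frac23W_1^3\Big)-\int_G\big(\mu W_{1,x}^2+\mu'W_{2,x}^2\big)\\
&-cA^2\int_{\cT\setminus G}d-cA\sT-L^2\sY^2+o(1)\sZ+C(A\mathsf m+\mathsf c).
\end{aligned}
\end{equation}

\textbf{Step 3: the sign.}
We claim that the right side of \eqref{main} is at most
\[ -c\sZ-\tfrac12L^2\sY^2+C(A\mathsf m+\mathsf c). \]
This proves the lemma, because $d\le C|w'|^2+C_1s^2\omega$ on $G$. By \eqref{H} we have $\sY\ge c\sE-C$. Fix $C_2$ such that $\sY\ge c\sE$ whenever $\sE\ge C_2$.

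\emph{Case 1: $\sE\ge C_2$.} By \eqref{norms},
\[ \|W_1\|_3^3\le\|W_1\|_2\|W_1\|_4^2\le C\sqrt{L\sZ}\,\sE. \]
So for any $\epsilon>0$ the first term of \eqref{main} is at most $\epsilon\sZ+C_\epsilon L\sE^2$. Since $L^2\sY^2\ge cL^2\sE^2$, the claim follows.

\emph{Case 2: $\sE\le C_2$ and $\sD\ge C_3$.} Here $\|W_1\|_3^3\le\|W_1\|_2^{3/2}\|W_1\|_6^{3/2}\le C\sZ^{3/4}$, and $\sZ\le\sD+C$. The claim follows if $C_3$ is a large constant.

\emph{Case 3: $\sE\le C_2$ and $\sD\le C_3$.} Now $\sZ\le C$. On $G$, \eqref{dE} gives
\[ \frac{\partial_\xi\cH}{s\omega}=Aw_u^2+2w_u+O\big(|w_\perp|+A|w||w_\perp|\big)+o(1)\big(A|w|^2+|w|\big). \]
The contribution of $B$ to $\sY$ is $O(\sqrt\sT)$, by \eqref{elem}. Together with \eqref{norms}, this gives for $i=1,2$
\begin{gather*}
\Big(\int\hat W_i^2\,dy+2\int\hat W_i\,dy\Big)^2\le2\sY^2+C\sT+o(1)\sZ,\\
\int_G\omega\Big(W_1^2+\frac23W_1^3\Big)\le\int\Big(\hat W_i^2+\frac23\hat W_i^3\Big)dy+\sqrt A\,\sT+o(1)\sZ.
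\end{gather*}
By Lemma \ref{lem:prof},
\[ (\mu+\mu')\int_GW_{i,x}^2\,dx=\Big(\frac{\gamma+1}2+O(s)\Big)\int y(1-y)\hat W_{i,y}^2\,dy. \]
We apply Lemma \ref{lem:KV} to $\hat W_1$ and $\hat W_2$, with $\delta_0$ independent of $A$, and average with the weights $\mu/(\mu+\mu')$ and $\mu'/(\mu+\mu')$. This bounds the first line of \eqref{main} by
\[ -c\|\hat W_1\|_2^2-cA^2\int_G|w'|^2+C\sY^2+C\sqrt A\,\sT+o(1)\sZ. \]
Since $\sE\le C\|\hat W_1\|_2^2+C\sT+o(1)\sZ$, the claim follows for large $A$.
\end{proof}

\subsection{Summing the steps}
\begin{proof}[Proof of Proposition \ref{prop:shock}]
By Lemmas \ref{lem:bad} and \ref{lem:exp}, a quiet step satisfies
\begin{equation}\label{quiet}
\Delta\F\le-cs\int_0^{t^*}\mathcal G\,dt+CsL\big(A^{-3/4}\mathsf m+A\,\mathsf c\big).
\end{equation}
The last term is at most $CsL^2/A$. If the step is interrupted, this is absorbed by the gain \eqref{jump} of the next step.

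Suppose the step is not interrupted. Since $d_I\le\int_I\hat d\,dt+Cs^2$, the maximal inequality gives $\mathsf m\le CLA^{1/4}\int_I\mathcal G$. So the term containing $\mathsf m$ is absorbed.

If $R^+<R_0$, then the cell $[(R^++2)L,(R^++3)L]$ is not calm. Apply Lemma \ref{lem:B} with $\epsilon=\eta\rho$ and, in units of $L$,
\[ K=[R^+-12,R^++4],\qquad K_0=[R^+-12,R^+-9]. \]
Its conclusion fails. Hence either $\iint_{I\times K}d>\eta\rho$, or $\int_{K_0}\E_*>\eta\rho L$ at every time in $I$. In both cases $\int_I\mathcal G\ge c\rho\,\omega((R^+-9)L)$. The left end is treated in the same way. Therefore
\[ \mathsf c\le Ce^{-cL}\rho^{-1}\int_I\mathcal G\,dt+Ce^{-cR_0L}. \]
Since $LA\rho^{-1}e^{-cL}=o(1)$, the first term is absorbed as well. We choose $R_0$ so that $Ae^{-cR_0L}\le\beta^2$.

We have shown that each step may be assigned a bound for $\Delta\F$ of at most
\begin{equation}\label{step}
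-\beta s\,|\Delta X-\sigma t^*|+C_As\beta^2t^*,
\end{equation}
where $\Delta X$ is the displacement of the center. For quiet steps this follows from the term $L^{-2}|\dot X-\sigma|^2$ in $\mathcal G$ and Young's inequality. For the other steps it follows from \eqref{jump}, \eqref{noisy}, and $|\Delta X-\sigma t^*|\le CL$, provided $\beta\le\beta_0(A)$. During an unfinished step, $\F$ increases by at most a constant.

Only finitely many steps occur in a bounded time interval. Each noisy step uses a fixed amount of the finite total dissipation. Each jump advances the center by $6L$, and jumps cannot occur far to the right, where $U$ is close to $U_*$ in $H^2$. Each interrupted step is followed by a jump, and the other quiet steps have length $T_0L$.

Start from the standard layer at $x_0+L$. Let $h$ interpolate linearly the centers at the ends of the steps, translated to the right by $(R_0+20)L$. To achieve $h(t_0)=x_0$, we precede the steps by a very short time interval in which $h$ moves from $x_0$ to its initial position.

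Let $\F^h$ be the functional of the sharp layer at $h$. By \eqref{mono}, up to additive constants depending on $A$ and $R_0$, we have $\F\le\F^h$ at $t_0$ and $\F^h\le\F$ at every later time. During the preliminary interval, \eqref{mono} also bounds the increase of $\F^h$ by such a constant. The change of $\F^h$ equals $\mathcal P-s\iint a\bar\theta d$. The dissipation at distance more than $4R_0L$ from $h$ enters both functionals in the same way, and was not used. Summing \eqref{step} and returning to the original variables proves the proposition.
\end{proof}

\section{Proof of main theorems}
Both theorems follow from one estimate.

\begin{prop}\label{prop:short}
For every $\K$ and $V_0$ there are $\epsilon_0,c_0,C>0$ with the following property. Let $\bar U(0)\in\mathcal D(\K,V_0,\epsilon_0,r)$ and $\bar U(t)=\cS_t\bar U(0)$. If $T$ and $E_0$ are finite and at most $c_0r$, then $E_T\le C(E_0+\sqrt{E_0T})$.
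\end{prop}
\begin{proof}
We fix $A$ as in Proposition \ref{prop:shock} for a compact neighborhood of $\K$. Constants now depend on $\K,V_0,A$, but not on $\epsilon_0$. We may assume $E_0>0$ by replacing it with any slightly larger number. Set $\beta=\min(\beta_0,\sqrt{E_0/T})$. We use two small parameters $\delta$ and $\ell$. Here $o(1)$ denotes a quantity which vanishes when first $\nu\to0$, then $\ell\to0$, and then $\delta\to0$.

\textbf{Step 1: the approximate solution.}
We construct a piecewise constant function $\Psi(t)$. Its initial value is a sampling of $\bar U(0)$ on a fine mesh. It equals $U_*$ outside a bounded set and is within $\delta$ of $\bar U(0)$ in $L^1$.

The fronts of $\Psi$ are of two kinds.
\begin{itemize}
\item \emph{Moving fronts} are shocks and rarefaction fronts of the families $1$ and $3$, with strength $s=[u]$.
\item \emph{Stationary fronts} are contacts, with strength $s=[\theta]$, and \emph{error fronts}, which carry an arbitrary jump $s=[\Psi]$.
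\end{itemize}
Fronts other than error fronts are called \emph{physical}, and contacts form family $2$. Shocks follow the paths of Proposition \ref{prop:shock}, restarted after each event below. The other fronts follow good lines, with speed $[p]/[u]$ for rarefactions and $0$ for stationary fronts. Thus $1$-fronts never move right and $3$-fronts never move left. There are two types of events.

\emph{Resolutions.} At each time in $\delta\mathbb N$, we replace the error fronts one by one by the solutions of their Riemann problems, cutting rarefactions into fronts of strength at most $\delta$. At $t=0$ all jumps are treated in this way.

\emph{Collisions.} Two adjacent fronts of strengths $s',s''$ can approach only if the left one is a $3$-front or the right one is a $1$-front. Two adjacent rarefaction fronts of the same family move apart. When two fronts collide, physical fronts of different families cross and keep their strengths. Fronts of the same family merge and their strengths add. The outgoing $1$-front is attached to the left state, and the outgoing $3$-front to the right state. The remaining discrepancy is $O(|s's''|)$, by the standard interaction estimates \cite[Chapter 7]{Br}. It is added to the incoming error front if there is one. Otherwise it forms a new error front.

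Between resolution times no physical front is created, and each pair of fronts collides at most once. So the numbers of fronts and events on $[0,T]$ are bounded by some $N_*$ independent of $\nu$ and $\ell$. The states depend only on the order of the events. Hence the shocks which can occur belong to a finite set independent of $\nu$ and $\ell$.

We keep the fronts apart as follows. Let $\ell_n=\ell(100N_*)^{-n}$, with $\ell$ smaller than the initial gaps. After the $n$th event all gaps will be at least $\ell_n$. We declare a collision when a gap falls to $\ell_n/2$, say between fronts at $x_1<x_2$. If this happens for several pairs at once, we choose one. We then place the outgoing fronts in this way:
\begin{itemize}
\item the $1$-front in $(x_1-\ell_n/8,x_1)$ and the $3$-front in $(x_2,x_2+\ell_n/8)$;
\item an incoming stationary front at its old position;
\item a new error front in $(x_1,x_2)$.
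\end{itemize}
At a resolution, the new fronts are placed within $\ell_n/8$ of the old one. For small $\nu$ this can be done with gaps at least $\ell_{n+1}$, using good lines where required. For small $\nu$ the tubes of Proposition \ref{prop:shock} are also disjoint and contain no other front.

\textbf{Step 2: bounds on the variation.}
Let $\mathcal I(t)$ be the sum of $|s's''|$ over past collisions and of $|s|$ over the error fronts resolved at positive times. Let $\mathcal J(t)$ be the part of this sum coming from collisions of two physical fronts. With $\chi(x)=e^{-|x|/r}$, define
\begin{gather*}
V=\sum_\alpha|s_\alpha|,\qquad V_{loc}=\sup_z\sum_\alpha\chi(x_\alpha-z)|s_\alpha|,\qquad \Lambda=\sum_\alpha\int|s_\alpha|\,|dx_\alpha|,\\
Q=\sum\chi(x_\alpha-x_{\alpha'})|s_\alpha s_{\alpha'}|.
\end{gather*}
The last sum is over pairs of physical fronts in which the family of the left front is at least that of the right one. The integral $\Lambda$ includes the displacements made at events. After the initial resolutions, $V\le C$ and $V_{loc}+Q\le C\epsilon_0$.

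We claim that, as long as $\Lambda\le\epsilon_0r$,
\begin{equation}\label{glimm}
V\le C,\qquad V_{loc}+\mathcal I\le C\epsilon_0,\qquad \operatorname{dist}(\Psi,\K)\le C\epsilon_0.
\end{equation}
We argue by continuity. Assume that $V$ has grown by at most $1$, and that $V_{loc}$ and $\operatorname{dist}(\Psi,\K)$ are at most a small constant $\epsilon_1$.

An error front lives for a time at most $\delta$. During that time it is crossed by fronts of total strength at most $C$. If it was created by $s',s''$, its size and the variation in time of its jump are therefore at most $C|s's''|$. So $\mathcal I\le C\mathcal J$, and the total strength created is at most $C\mathcal J$.

A collision of physical fronts removes at least $\frac12|s's''|$ from $Q$. Resolutions add at most $C\epsilon_1\mathcal J$ in total, and motion adds at most $C\epsilon_1\Lambda/r$. Thus
\[ \tfrac12\mathcal J\le C\epsilon_0+C\epsilon_1\mathcal J+C\epsilon_1\Lambda/r,\qquad V_{loc}\le C\epsilon_0+C\mathcal J+\Lambda/r. \]
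This proves the first two bounds in \eqref{glimm}.

Finally, $\|\Psi(t)-\Psi(0)\|_{L^1}\le C\Lambda+CN_*\ell$. So each interval of length $r$ contains a point where $\Psi$ is within $C\epsilon_0$ of $\K$. The bound on $V_{loc}$ then gives the third bound. When $r=\infty$ we use instead that $\Psi=U_*$ near infinity.

\textbf{Step 3: the weight.}
Define
\[ \log a(t,x)=A\sum_{\substack{3\text{-shocks}\\x_\alpha<x}}|s_\alpha|+A\sum_{\substack{1\text{-shocks}\\x_\alpha>x}}|s_\alpha|-A'\mathcal I(t),\qquad \F(t)=\int a\,\E(U^\nu|\Psi)\,dx, \]
where $A'$ is large depending on $A$. By \eqref{glimm}, $c\le a\le C$. Let $\mathbf a=(a,a\bar p,a\bar\theta)$, where $\bar p,\bar\theta$ are the pressure and temperature of $\Psi$. From left to right, each component of $\mathbf a$ is nondecreasing across a $3$-front and nonincreasing across a $1$-front. For shocks this uses that $A$ is large.

We claim that $\mathbf a$ does not increase at any point during an event. Consider a collision, and first ignore the change of $\mathcal I$. The total strength of the shocks of each family does not increase. So $\mathbf a$ does not increase away from the collision. By the monotonicity across the outgoing fronts, it does not increase anywhere outside $(x_1,x_2)$.

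If the front at $x_1$ is a $3$-front, the old value of $\mathbf a$ in $(x_1,x_2)$ is at least the old value to the left of $x_1$. The new values in $(x_1,x_2)$ are reached from the left by crossing at most a $1$-front and a new error front. So they exceed the old value by at most $C|s's''|$. The case of a $1$-front at $x_2$ is symmetric. At a resolution, $\mathbf a$ increases by at most $C|s|$. In all cases the factor $e^{-A'\mathcal I}$ removes the increase, which proves the claim.

The three components of $\mathbf a$ are the coefficients of $c_v\theta+u^2/2$, $v$, and $-S$ in $a\E$. So at an event $a\E$ does not increase where $\Psi$ is unchanged. Elsewhere it increases by at most
\[ C(1+|u|+\max(S,0))\le C(1+\sqrt{\E_*}). \]
Each event changes $\Psi$ on a set of measure at most $\ell$, and $\int\E_*$ is bounded uniformly in $\nu$. Hence all events together increase $\F$ by $o(1)$.

\textbf{Step 4: the productions.}
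Let $\Xi(t)=\sum_{\rm shocks}\int_0^t|s_\alpha||\dot x_\alpha-\sigma_\alpha|$. By Proposition \ref{prop:shock}, the shocks and the dissipation together contribute at most
\[ -c\beta\,\Xi+C\beta^2T+o(1) \]
to the change of $\F$. The weight is continuous across all other fronts. By Lemma \ref{lem:rar}, rarefactions contribute at most $C\delta^2T+o(1)$. At a stationary front,
\[ [F]=-[\bar p]u-[\bar u]\Sigma+[\bar\theta]g+[\bar p\bar u]. \]
For a contact only $[\bar\theta]g$ remains, and it contributes $o(1)$ on a good line.

For an error front created by $s',s''$, the coefficients of $a[F]$ have size and variation in time at most $C|s's''|$. Here we use that $a$ is nonincreasing in time at its location. Summation by parts and Lemma \ref{lem:flux} bound its production by
\[ C|s's''|\big(\varpi(\delta)+\delta+\nu^{1/4}+\sup\F\big). \]
By \eqref{glimm}, these terms sum to at most $o(1)+C\epsilon_0\sup\F$.

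By \eqref{elem}, $\F(0)\le CE_0+o(1)$. For small $\epsilon_0$ we conclude that $\sup\F+\beta\,\Xi\le C(E_0+\beta^2T)+o(1)$. With our choice of $\beta$,
\begin{equation}\label{FX}
\sup\F\le CE_0+o(1),\qquad \Xi\le C\big(E_0+\sqrt{E_0T}\big)+o(1).
\end{equation}
Now $\Lambda\le CT+\Xi+o(1)$. If $c_0$ is a small multiple of $\epsilon_0$, then $\Lambda$ stays below $\epsilon_0r/2$. Hence the construction and \eqref{FX} extend to all of $[0,T]$.

\textbf{Step 5: comparison with the Euler solution.}
By \eqref{lip} and the error formula \cite[Theorem 2.9]{Br}, $\|\Psi(t)-\cS_t\Psi(0)\|_{L^1}$ is bounded by a constant times the sum of the $L^1$ jumps of $\Psi$ at events and
\[ \int_0^t\liminf_{z\to0+}z^{-1}\|\Psi(t'+z)-\cS_z\Psi(t')\|_{L^1}\,dt'. \]
The integrand is a sum over the fronts. A shock contributes $C|s||\dot x-\sigma|$, a rarefaction front contributes $C\delta|s|$, and a contact contributes nothing. An error front contributes $C|s|$, for a time at most $\delta$. Therefore
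\[ \|\Psi(t)-\bar U(t)\|_{L^1}\le C\,\Xi+o(1). \]
Both functions are bounded, so \eqref{elem} gives $\int\E(U^\nu|\bar U)\le C\F+C\,\Xi+o(1)$. The proposition follows from \eqref{FX}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Apply Proposition \ref{prop:short} with $\K$ a small ball around $U_*$, $V_0=1$, and $r=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
Divide $[0,T]$ into $n$ intervals of length at most $c_0r$. Proposition \ref{prop:short} asks nothing of the viscous data beyond a bound on their relative energy. It can therefore be applied on each interval in turn. For $E_0$ below a threshold depending on $n$ and $r$, this gives $E_T\le CE_0^\alpha$ with $\alpha=2^{-n}$.

For larger $E_0$, \eqref{rel} and \eqref{elem} give
\[ E_T\le CE_0+C\sup_t\|\bar U(t)-U_*\|_{L^2}^2\le CE_0. \]
The convergence of the conserved variables follows from \eqref{elem}.
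\end{proof}

\section{Application to large data and other conductivities}\label{sec:app}
\begin{proof}[Proof of Corollary \ref{cor}]
The variation of $\bar U(0)$ is a finite measure whose atoms are at most $\epsilon_0/2$. So for some $r>0$ it gives mass at most $\epsilon_0$ to every interval of length $r$. Proposition \ref{prop:short} applies with $T=c_0r$.
\end{proof}

Mollifications of $\bar U(0)$ give $E_0=0$. For constant $k$, the corresponding viscous solutions exist globally by \cite{LSX}. Thus every Euler solution in Theorems \ref{thm:large} and \ref{thm:small} is in fact attained as an inviscid limit.

Finally, let the heat conductivity be $\nu\kappa(\theta)$ for an arbitrary smooth positive $\kappa$, for example a constant. Suppose that the temperatures $\theta^\nu$ remain in a fixed compact subinterval of $(0,\infty)$. We can choose an admissible $k$ with $\theta k(\theta)=\kappa(\theta)$ on that interval. Theorems \ref{thm:large} and \ref{thm:small} then hold for this family, with constants depending on the interval and with no pointwise assumption on the density or the velocity. We do not know how to remove this temperature bound for constant $\kappa$. Our treatment of contacts relies on the estimate $|g|\le C\nu\sqrt{dp}$, which then fails in cold, dense regions.

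\begin{thebibliography}{CCVW}
\bibitem[BB]{BB} S. Bianchini and A. Bressan, Vanishing viscosity solutions of nonlinear hyperbolic systems, \emph{Ann. of Math.} 161 (2005), 223--342.
\bibitem[Br]{Br} A. Bressan, \emph{Hyperbolic Systems of Conservation Laws: The One-Dimensional Cauchy Problem}, Oxford University Press, 2000.
\bibitem[BG]{BG} A. Bressan and G. Guerra, Unique solutions to hyperbolic conservation laws with a strictly convex entropy, arXiv:2305.10737.
\bibitem[CCVW]{CCVW} G. Chen, J. Cheng, A. Vasseur, and Y. Wang, Uniqueness and stability of planar shock wave to 2D compressible Euler equations in the vanishing viscosity limit of compressible Navier--Stokes equations, arXiv:2610.10341.
\bibitem[CFK]{CFK} G. Chen, C. Faile, and S. Krupa, Solutions to conservation laws are H\"older-stable in $L^2$ in the weak-BV setting, preprint, 2025.
\bibitem[CKaV]{CKaV} G. Chen, M.-J. Kang, and A. Vasseur, From Navier--Stokes to BV solutions of the barotropic Euler equations, arXiv:2401.09305.
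\bibitem[CKrV]{CKrV} G. Chen, S. Krupa, and A. Vasseur, Uniqueness and weak-BV stability for $2\times2$ conservation laws, \emph{Arch. Ration. Mech. Anal.} 246 (2022).
\bibitem[CV]{CV} G. Chen and A. Vasseur, $L^2$ stability and weak-BV uniqueness for nonisentropic Euler equations, preprint.
\bibitem[CFL]{CFL} G.-Q. Chen, H. Frid, and Y. Li, Uniqueness and stability of Riemann solutions with large oscillation in gas dynamics, \emph{Comm. Math. Phys.} 228 (2002).
\bibitem[CP]{CP} G.-Q. Chen and M. Perepelitsa, Vanishing viscosity limit of the Navier--Stokes equations to the Euler equations for compressible fluid flow, \emph{Comm. Pure Appl. Math.} 63 (2010).
\bibitem[EEK]{EEK} S. Eo, N. Eun, and M.-J. Kang, Stability of a Riemann shock in a physical class: from Brenner--Navier--Stokes--Fourier to Euler, arXiv:2411.03613.\bibitem[Fa]{Fa} C. Faile, Necessary and sufficient conditions for $a$-contraction, arXiv preprint, April 2025.
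\bibitem[FLV]{FLV} C. Faile, I. Lacroix-Violet, and A. Vasseur, Uniqueness and stability of entropy waves among vanishing dissipation limits from the Navier--Stokes--Fourier system, arXiv:2610.14383.
\bibitem[GKV]{GKV} W. Golding, S. Krupa, and A. Vasseur, Sharp $a$-contraction estimates for small extremal shocks, \emph{J. Hyperbolic Differ. Equ.} 20 (2023).
\bibitem[GX]{GX} J. Goodman and Z. Xin, Viscous limits for piecewise smooth solutions to systems of conservation laws, \emph{Arch. Ration. Mech. Anal.} 121 (1992).
\bibitem[HWY]{HWY} F. Huang, Y. Wang, and T. Yang, Vanishing viscosity limit of the compressible Navier--Stokes equations for solutions to a Riemann problem, \emph{Arch. Ration. Mech. Anal.} 203 (2012).
\bibitem[KV]{KV} M.-J. Kang and A. Vasseur, Contraction property for large perturbations of shocks of the barotropic Navier--Stokes system, \emph{J. Eur. Math. Soc.} 23 (2021); arXiv:1712.07348.
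\bibitem[KVW]{KVW} M.-J. Kang, A. Vasseur, and Y. Wang, Time-asymptotic stability of generic Riemann solutions for compressible Navier--Stokes--Fourier equations, \emph{Arch. Ration. Mech. Anal.} (2025).
\bibitem[LSX]{LSX} K. Li, X. Shu, and X. Xu, Global existence of strong solutions to compressible Navier--Stokes system with degenerate heat conductivity in unbounded domains, arXiv:1809.00609.
\bibitem[LWW]{LWW} L.-A. Li, D. Wang, and Y. Wang, Vanishing viscosity limit to two interacting shocks from the same family for the compressible Navier--Stokes equations, arXiv:2608.06173.
\bibitem[SV]{SV} D. Serre and A. Vasseur, About the relative entropy method for hyperbolic systems of conservation laws, \emph{Contemp. Math.} 658 (2016).
\bibitem[VW]{VW} A. Vasseur and Y. Wang, The inviscid limit to a contact discontinuity for the compressible Navier--Stokes--Fourier system using the relative entropy method, \emph{SIAM J. Math. Anal.} 47 (2015).
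\end{thebibliography}
\end{document}
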